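\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\Zo}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Elliptic points attracting positive volume]{Elliptic Fixed Points of Polynomial Maps\\ Attracting a Set of Positive Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct cubic polynomial maps of $\C^2$ with a non-resonant elliptic fixed point which attracts a subset of the Julia set of positive Lebesgue measure. In particular, P\'erez-Marco's theorem that no orbit converges to an irrationally indifferent fixed point fails in dimension two, even for polynomial maps.
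\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $F$ be a holomorphic map fixing the origin of $\C^d$. The fixed point is \emph{elliptic} if its eigenvalues have modulus $1$. We call it \emph{non-resonant} if they are multiplicatively independent. In that case $F$ is formally conjugate to a rotation. Can an orbit nevertheless converge to the origin without landing on it? For $d=1$, this question goes back to Dulac and Fatou.

The answer is known to be negative:
\begin{itemize}
\item if the eigenvalues satisfy Brjuno's condition, since $F$ is then linearizable \cite{br};
\item if $d=1$, by a theorem of P\'erez-Marco \cite{pm};
\item if $F$ is triangular, by applying that theorem to one coordinate after another.
\end{itemize}
Lyubich, Radu and Tanase \cite{lrt} extended P\'erez-Marco's theorem to germs of $\C^2$ with one irrationally indifferent and one contracting eigenvalue: only the strong stable manifold is attracted. On the other hand, resonances can create attracting domains (\cite{ha}, \cite{bz}, \cite{brz}). Outside the holomorphic category, Fayad, Marco and Sauzin \cite{fms} built smooth symplectic maps of $\R^6$ with an orbit attracted by a non-resonant elliptic point.

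We know of no published answer to the question for $d\geq 2$. We show that the answer is positive already among polynomial maps, where only finitely many coefficients can be adjusted.

\begin{theorem}\label{th_orbit}
There is a cubic polynomial map of $\C^2$, extending to an endomorphism of $\mathbb P^2$, which has a non-resonant elliptic fixed point and an orbit that converges to this point without landing on it.
\end{theorem}

Products with suitable cubic polynomials give examples in every dimension $d\geq2$. We will prove much more. For $\theta=(\lambda,\mu,s)$, set
\[P_\lambda(z):=\lambda\Bigl(z+z^2+\frac{z^3}3\Bigr),\qquad
F_\theta(z,w):=\bigl(P_\lambda(z)+sz^2w,\;P_\mu(w)+szw^2\bigr).\]
Our parameter space is $\mathcal P:=\{|\lambda|=|\mu|=1,\ |s|<1/3\}$. For $\theta\in\mathcal P$, the cubic part of $F_\theta$ vanishes only at $0$. Hence $F_\theta$ extends to $\mathbb P^2$, and the set $K_\theta$ of points with bounded orbit is compact. Its boundary is contained in the Julia set.

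\begin{theorem}\label{th_volume}
For a dense set of parameters $\theta\in\mathcal P$, the origin is a non-resonant elliptic fixed point of $F_\theta$, and there is a compact set $E\subset\partial K_\theta$ of positive volume on which the iterates of $F_\theta$ converge uniformly to the origin.
\end{theorem}

So the fixed point is an attractor in the sense of Milnor \cite{mi}, although it is formally linearizable and belongs to the Julia set. Theorem \ref{th_orbit} follows, since the origin has only countably many iterated preimages. Our method does not produce an attracted open set, and our maps are not globally invertible.

The proof uses
\begin{itemize}
\item successive perturbations within a fixed polynomial family, each losing little measure, as in the work of Buff and Ch\'eritat \cite{bc};
\item two frequencies which are perturbed in turn, as in Yoccoz's counterexample to the Denjoy--Koksma inequality on the two-torus \cite{y};
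\item parabolic implosion and horn maps (\cite{la}, \cite{sh}, \cite{be}). An implosion influenced by a second parabolic coordinate also appears, in a different form, in \cite{abdpr}.
\end{itemize}

\section{The construction}

If an orbit is given, $\varphi_t$ denotes the value of a function $\varphi$ at time $t$. We write $\varphi^+$ for $\varphi\circ F_\theta$.

\begin{definition}
A parameter $\theta=(\lambda,\mu,s)\in\mathcal P$ is \emph{admissible} if $\lambda$ and $\mu$ are roots of unity whose orders $a$ and $b$ are distinct primes, both at least $5$. We then denote by $\B_\theta$ the set of points whose orbit satisfies
\[\log|z_t|\sim-\frac1a\log t\quad\text{and}\quad\log|w_t|\sim-\frac1b\log t\qquad\text{as }t\to+\infty.\]
\end{definition}

Admissible parameters are dense in $\mathcal P$. We will see in lemma \ref{lem_basin} that $\B_\theta$ is open and not empty.

\subsection{Strategy of the proof}

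Everything rests on one perturbation statement.

\begin{proposition}\label{prop_key}
Let $\theta_0=(\lambda_0,\mu,s_0)$ be admissible, let $E\subset\B_{\theta_0}$ be compact, let $O$ be an open set meeting $\B_{\theta_0}$, and let $\delta>0$. There are an admissible $\theta=(\lambda,\mu,s)$ and a compact set $E'\subset E\cap\B_\theta$ such that
\begin{enumerate}
\item $|\theta-\theta_0|<\delta$, and the order of $\lambda$ exceeds $1/\delta$;
\item $\vol(E')\geq\vol(E)-\delta$;
\item $|F_\theta^t-F_{\theta_0}^t|<\delta$ on $E'$, for all $t\geq0$;
\item $O$ is not contained in $K_\theta$.
\end{enumerate}
\end{proposition}

By symmetry, the same holds with the roles of $\lambda$ and $\mu$ exchanged.

\begin{proof}[Proof of theorem \ref{th_volume} assuming proposition \ref{prop_key}]
Start with any admissible $\theta_0$ and a compact set $E_0\subset\B_{\theta_0}$ of positive volume. Let $(O_n)$ be a countable basis of open sets of $\C^2$. Define $(\theta_{n+1},E_{n+1})$ from $(\theta_n,E_n)$ by the proposition, with some $\delta_n>0$, perturbing $\lambda$ when $n$ is even and $\mu$ when $n$ is odd. Take $O=O_n$ if $O_n$ meets $E_n$, and $O=\C^2$ otherwise.

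Let $k_n$ be the smaller of the two orders at $\theta_{n+1}$. The following properties hold at $\theta_{n+1}$, and therefore on a closed neighborhood $N_n$ of $\theta_{n+1}$ in $\mathcal P$:
\begin{itemize}
\item $\lambda^i\mu^j\neq1$ whenever $0<\max(|i|,|j|)<k_n$;
\item if $O_n$ meets $E_n$, then $O_n\not\subset K_\theta$.
\end{itemize}
Choose the $\delta_n$ so small that $\sum\delta_n<\vol(E_0)$ and that $(\theta_n)$ converges to a parameter $\theta\in\bigcap N_n$, as close to $\theta_0$ as we wish. Since $k_n\to+\infty$, the origin is non-resonant for $F_\theta$.

The compact set $E:=\bigcap E_n$ has positive volume. On $E$, we have $|F_\theta^t-F_{\theta_n}^t|\leq\sum_{k\geq n}\delta_k$ for all $t$ and $n$, and $F_{\theta_n}^t\to0$ uniformly as $t\to+\infty$ (lemma \ref{lem_basin}). Hence $F_\theta^t\to0$ uniformly on $E$. Finally, every $O_n$ which meets $E$ also meets the complement of $K_\theta$, so $E\subset\partial K_\theta$.
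\end{proof}

\begin{remark}
Property (3) is the one that has no analogue in dimension one. When $\lambda_0$ is perturbed, an orbit of $P_\lambda$ passes by the origin and comes out again, to a distance governed by its \'Ecalle height. In our setting, the slow decay of $w$ makes this height drift like $\log t$. The longer the passage, the smaller the excursion which follows it.
\end{remark}

From now on, $\lambda_0$ and $\mu$ are fixed roots of unity, of distinct prime orders $a,b\geq5$.

\subsection{The resonant maps}\label{sec_normal}

Let $\lambda$ be close to $\lambda_0$ and write $\lambda^a=e^{i\eps}$ with $\eps$ small. Near the origin, $F_\theta$ has the form
\[(x,y)\mapsto(\lambda xe^{f},\mu ye^{g})\quad\text{with $f$ divisible by $x$ and $g$ divisible by $y$.}\]
We have $\lambda_0^i\mu^j=1$ only if $a$ divides $i$ and $b$ divides $j$. Any other monomial $cx^iy^j$ of $f$ is removed, at the cost of terms of higher degree, by replacing $x$ with $x\exp\bigl(cx^iy^j/(1-\lambda^i\mu^j)\bigr)$. This preserves the above form. The same applies to $g$. We remove in this way, in a fixed order, all such monomials of degree at most $3\max(a,b)$.

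We get coordinates $(x,y)$, holomorphic in $(\lambda,s)$, such that $x/z$ and $y/w$ are holomorphic and equal to $1$ at the origin, and
\begin{align*}
f&=x^a\bigl(f_0+f_1x^a+f_2y^b+O(r^2)\bigr)+O(|x|r^3),\\
g&=y^b\bigl(g_0+O(r)\bigr)+O(|y|r^3),
\end{align*}
where $r\asymp\max(|x|^a,|y|^b)$. On the axis $y=0$, the coordinate $x$ does not depend on $s$. For $s=0$, the change of coordinates is a product. The polynomial $P_\lambda$ has a single critical point, hence at most one cycle of petals. So $f_0$ and $g_0$ do not vanish.

Set
\[Z:=-\frac{e^{i\eps}}{af_0x^a},\qquad W:=-\frac1{bg_0y^b},\qquad r:=\max\Bigl(\frac1{|Z|},\frac1{|W|}\Bigr).\]
Expanding $Z^+=e^{-i\eps}Ze^{-af}$ and $W^+=We^{-bg}$, we find, uniformly in $s$,
\begin{align}
Z^+&=e^{-i\eps}Z+1+\frac\kappa Z+\frac{\gamma}W+O\bigl(r^2+|\eps|r+|Z|r^3\bigr),\label{eq_Z}\\
W^+&=W+1+O\bigl(r+|W|^{1-1/b}r^3\bigr).\label{eq_W}
\end{align}
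Here $\kappa$ is a constant, and $\gamma=\gamma(s)$ is the value of $-f_2/(bf_0g_0)$ at $\lambda=\lambda_0$. It is a polynomial in $s$. The next lemma is proved in appendix \ref{app}.

\begin{lemma}\label{lem_gamma}
The polynomial $\gamma$ is not constant.
\end{lemma}

In the next two lemmas, $\theta=(\lambda_0,\mu,s)$, so that $\eps=0$.

\begin{lemma}\label{lem_basin}
The set $\B_\theta$ is not empty, and $\{(p,s)~;~p\in\B_\theta\}$ is open. Locally uniformly on this set,
\[W_t=t+O(\log t)\quad\text{and}\quad Z_t-\kappa\log Z_t=t+\gamma\log t+\Phi(p,s)+o(1),\]
where $\Phi$ is holomorphic. The function $\Phi(\cdot,s)$ is not constant on any open set.
\end{lemma}

\begin{proof}
Let $V_T:=\{|Z-T|<T/2,\ |W-T|<T/2\}$. On $V_T$, both $Z$ and $W$ increase by $1+O(1/T)$. So for $T$ large, $F_\theta(V_T)\subset V_{T+1}$ and $V_T\subset\B_\theta$. Conversely, along an orbit in $\B_\theta$, the increments in \eqref{eq_Z} and \eqref{eq_W} tend to $1$. Hence $F_\theta^T(p)\in V_T$ for all large $T$. This gives openness.

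Summing the increments, we get that $Z_t$ and $W_t$ are $t+O(\log t)$. The increment of $Z-\kappa\log Z$ is then
\[1+\frac\gamma{W_t}+O(t^{-2})=1+\frac\gamma t+O(t^{-2}\log t),\]
which gives $\Phi$. The same summation shows that $\Phi=Z+O(\log T)$ on $V_T$. So for $T$ large, $\Phi$ is not constant on any component of $V_T$. The last claim follows, because $F_\theta$ is open and $\Phi^+=\Phi+1$.
\end{proof}

\begin{lemma}\label{lem_escape}
If an open ball $B$ contains points $p,p'\in\B_\theta$ such that $z_t(p')/z_t(p)$ does not tend to $1$, then $B\not\subset K_\theta$.
\end{lemma}

\begin{proof}
Suppose $B\subset K_\theta$. By Vitali's theorem, $F_\theta^t\to0$ on $B$. Shrinking $B$ slightly, we may assume that the convergence is uniform. Then for $t$ large, the analytic set $\{z_tw_t=0\}\subset B$ does not depend on $t$. Its complement $B'$ is connected and contains $p$ and $p'$.

On $B'$, the negative harmonic functions $\log|z_t|/\log t$ converge to $-1/a$ near $p$, hence everywhere by Harnack's theorem. The same argument applies to $w_t$. So $B'\subset\B_\theta$. By lemma \ref{lem_basin}, $(z_t/z_t(p))^a\to1$ locally uniformly on $B'$. Since $B'$ is connected, $z_t/z_t(p)\to1$ on $B'$. This is a contradiction.
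\end{proof}

\subsection{The control of the passage}\label{sec_passage}

Write $\lambda_0=e^{2i\pi n_0/a}$. By Dirichlet's theorem, there are infinitely many primes $q$ such that $n:=(1+n_0q)/a$ is an integer. For such a prime, which will always be assumed large, set
\[\lambda:=e^{2i\pi n/q},\qquad\eps:=\frac{2\pi}q,\qquad m:=qb.\]
Then $\lambda$ has order $q$, $\lambda^a=e^{i\eps}$, and $\lambda\to\lambda_0$ as $q\to+\infty$. We study $F:=F_{(\lambda,\mu,s)}$. All constants are independent of $q$ and $s$.

\subsubsection{A time coordinate}

The affine part of \eqref{eq_Z} is a rotation with center $Z_*:=1/(1-e^{-i\eps})\sim1/(i\eps)$. Set
\[\Xi:=1-\frac Z{Z_*}\quad\text{and}\quad S:=\frac Z\Xi,\quad\text{so that}\quad\frac1\Xi=1+\frac S{Z_*}.\]
Note that $S$ is a M\"obius function of $x^a$, equal to $-Z_*$ at $x=0$. Fix a large $R$ and let
\[\Omega:=\bigl\{S\in\C~;~|S|>R,\ S\notin-i\R_+,\ |1+S/Z_*|<2\bigr\}.\]
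On $\Omega$ we have $|\Xi|>1/2$ and $|Z|>|S|/2$. With $\arg S\in(-\pi/2,3\pi/2)$, define
\[\tau:=\frac1{i\eps}\log\Bigl(1+\frac S{Z_*}\Bigr)-\kappa\log S\quad\text{and}\quad U:=e^{i\eps\tau}=\frac{S^{-i\eps\kappa}}\Xi.\]
The function $U$ is holomorphic on $\Omega$. The function $\tau$ is defined modulo $q$, and we call $\im\tau$ the \emph{height}. As $q\to+\infty$ with $Z$ bounded, the principal branch of $\tau$ converges to $\tau_\infty:=Z-\kappa\log Z$. We also have
\begin{equation}\label{eq_Xi}
\Xi=e^{-i\eps\tau}\bigl(1+O(\eps\log q)\bigr).
\end{equation}

\begin{lemma}\label{lem_zone}
There is $h_0>0$ such that $U$ is an isomorphism from $\Zo:=\{S\in\Omega~;~\im\tau>h_0\}$ to the disk $D(0,e^{-\eps h_0})$. The set $\Zo$ contains $\{|\Xi|\geq3/2\}$, and
\begin{equation}\label{eq_dist}
\dist(\tau,q\Z)\leq C|Z|\quad\text{on }\Zo\cap\{|\Xi|\leq2\}.
\end{equation}
In particular, $\min(\im\tau,q)\leq C|Z|$ on $\Zo$.
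\end{lemma}

\begin{proof}
We check that the height is bounded above on $\partial\Omega$. This is clear where $|S|=R$. If $S=-i\ell$ is on the slit, then $1+\ell\sin\eps\leq|1+S/Z_*|\leq2$, so the height is at most $-\ell/4+O(\log\ell)$. Where $|1+S/Z_*|=2$, it is $-\eps^{-1}\log2+O(\log q)$. So for $h_0$ large, $U:\Zo\to D(0,e^{-\eps h_0})$ is proper. It has a single zero, which is simple. Thus it is an isomorphism.

The set $\{|\Xi|\geq3/2\}$ is the disk $|S+Z_*|\leq\frac23|Z_*|$. It lies in $\Omega$, and the height there is at least $\eps^{-1}\log(3/2)-O(\log q)$. Where $1/2\leq|\Xi|\leq2$, the principal branch satisfies $|\log(1+S/Z_*)|\leq C\eps|S|$, which gives \eqref{eq_dist}. Where $|\Xi|\geq2$, we have $|Z|\geq|Z_*|$.
\end{proof}

\begin{lemma}\label{lem_step}
There is $h_1>h_0$ with the following property. At a point where $S\in\Zo$, $\im\tau\geq h_1$, $|\Xi|\leq2$ and $|Z|\leq4|W|$, we have $S^+\in\Zo$ and
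\begin{equation}\label{eq_tau}
\tau^+=\tau+1+\frac1\Xi\Bigl(\frac\gamma W+i\eps\kappa\Bigr)+O(r^2),
\end{equation}
where $\tau$ is continued along the segment $[S,S^+]$.
\end{lemma}

\begin{proof}
Here $r\asymp1/|Z|$, and $\eps=O(r)$ because $|Z|\leq3|Z_*|$. So \eqref{eq_Z} reads $Z^+=e^{-i\eps}Z+1+Q$ with $Q=\kappa/Z+\gamma/W+O(r^2)$. Then $\Xi^+=e^{-i\eps}\Xi-Q/Z_*$, whence
\[\log\frac{\Xi^+}\Xi=-i\eps\Bigl(1+\frac Q\Xi+O(r^2)\Bigr)\quad\text{and}\quad\log\frac{S^+}S=\frac1Z+O(r^2).\]
The segment $[S,S^+]$ has bounded length, and $d\tau/dS$ is bounded along it. So it stays in $\Zo$ if $h_1-h_0$ is large. We get $\tau^+-\tau=1+Q/\Xi-\kappa/Z+O(r^2)$. We conclude with the identity $1/(Z\Xi)-1/Z=1/(Z_*\Xi)$.
\end{proof}

\subsubsection{A bidisk on which $m$ iterates are controlled}

Given $h_2>h_1$, set
\[\zeta:=\bigl(e^{\eps h_2}U\bigr)^{1/a}\quad\text{and}\quad\omega:=(4m/W)^{1/b}.\]
By lemma \ref{lem_zone}, $\zeta$ is a univalent function of $x$ on $\{S\in\Zo\}$, vanishing at $x=0$. The function $\omega$ is a multiple of $y$. In the coordinates $(\zeta,\omega)$, the unit bidisk $\D^2$ is the set $\{\im\tau>h_2,\ |W|>4m\}$.

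\begin{lemma}\label{lem_bidisk}
There are $h_2$ and $M\geq1$ such that on $\D^2$, for $0\leq j\leq m$,
\begin{equation}\label{eq_AB}
\begin{gathered}
F^j(\zeta,\omega)=\bigl(\lambda^j\zeta e^{A_j/q},\,\mu^j\omega e^{B_j/b}\bigr),\\
|A_j|\leq M,\quad|B_j|\leq M,\quad A_j(0,\omega)=B_j(\zeta,0)=0,
\end{gathered}
\end{equation}
with $A_j$ and $B_j$ holomorphic. Moreover, $|B_j|\leq\log2$.
\end{lemma}

\begin{proof}
Consider the larger closed bidisk $\mathcal D:=\{\im\tau\geq h_1,\ |W|\geq q\}$. At points of $\mathcal D$ where $|\Xi|\leq2$, we have $|Z|\leq q$, so lemma \ref{lem_step} applies. At the other points, $r=O(\eps)$, so $Z$ and $\Xi$ are multiplied by $1+O(\eps)$. In both cases, $S^+\in\Zo$ and $U^+/U=1+O(\eps)$. Thus $A_1$ and $B_1$ are holomorphic on $\mathcal D$. They vanish on the required axes, because $f$ and $g$ do. Along an orbit to which lemma \ref{lem_step} applies,
\[A_j=\frac{2i\pi}a(\tau_j-\tau_0-j)\quad\text{and}\quad B_j=\log\frac{W_0}{W_j}.\]

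Let $M_0\geq1$ be a constant to be chosen, and set $h_2:=h_1+2M_0$. We prove by induction on $j$ that $|A_j|\leq2\pi M_0/a$ and $|B_j|\leq\log2$ on $\overline\D{}^2$. Suppose this holds up to some $j<m$. Then the first $j$ iterates of $\overline\D{}^2$ lie in $\mathcal D$, so $A_{j+1}$ and $B_{j+1}$ are defined. By the maximum principle, it suffices to bound them on the torus $|\zeta|=|\omega|=1$.

On an orbit starting there, \eqref{eq_Xi} gives $|\Xi_t|\leq2$ for $t\leq j$, and \eqref{eq_dist} gives $r_t\leq C/\dist(\tau_0+t,q\Z)$. Hence
\[\sum_{t\leq j}r_t=O(\log q)\quad\text{and}\quad\sum_{t\leq j}r_t^2=O(1),\]
with constants independent of $M_0$. The middle term of \eqref{eq_tau} is $O(1/m)$. So $|\tau_{j+1}-\tau_0-(j+1)|$ is bounded by a constant independent of $M_0$, and we take $M_0$ larger than this constant. By \eqref{eq_W}, $|W_{j+1}-W_0|\leq m+o(m)\leq|W_0|/2$. This completes the induction.
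\end{proof}

\subsubsection{The drift of the height}

\begin{lemma}\label{lem_climb}
Let $L\subset\C^2$ and $D\subset D(0,1/3)$ be compact sets such that $L\subset\B_{(\lambda_0,\mu,s)}$ and $\im\gamma(s)>0$ for all $s\in D$. Let $J\geq1$ be an integer. There is $T$ such that for $q$ large, for all $(p,s)\in L\times D$ and $T\leq t\leq(J+1)m$, the orbit of $p$ under $F$ satisfies $S_t\in\Zo$ and
\begin{equation}\label{eq_climb}
|W_t-t|\leq t^{1-1/b},\qquad\tau_t=t+\gamma\log\min(t,q)+O(1).
\end{equation}
In addition, as $q\to+\infty$, uniformly for $p,p'\in L$ and $s\in D$,
\begin{equation}\label{eq_phase}
\tau_{Jm}(p,s)-\tau_{Jm}(p',s)\longrightarrow\Phi(p,s)-\Phi(p',s).
\end{equation}
\end{lemma}

Here $\tau_T$ is the principal branch, and $\tau_t$ is obtained by continuation along the orbit.

\begin{proof}
For fixed $T$, as $q\to+\infty$, the orbit up to time $T$ converges to the orbit for $\lambda_0$. By lemma \ref{lem_basin}, the limit of $\tau_T$ is $T+\gamma\log T+\Phi$, up to an error which tends to $0$ as $T\to+\infty$. Note also that for $T\leq\min(t,q)$,
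\[\Sigma_t:=\sum_{T\leq j<t}\Bigl(\frac\gamma j+i\eps\kappa\Bigr)e^{i\eps j}=\gamma\log\frac{\min(t,q)}T+O(1).\]
To see this, use $|e^{i\eps j}-1|\leq\eps j$ for $j\leq q$, and summation by parts for $j>q$. Let $C_1$ exceed by $2$ the sum of this $O(1)$ bound and $\sup_{L\times D}|\Phi|$. We take $T$ large, then $q$ large, and prove \eqref{eq_climb} by induction with $C_1$ as the bound for $O(1)$. We also prove $|Z_t|\leq2t$.

These estimates hold at time $T$. Suppose they hold for $T\leq j<t$. For such $j$, the height is at least $h_1$, because $\im\gamma>0$. By \eqref{eq_Xi}, $\Xi_j=e^{-i\eps j}(1+O(\eps\log q))$. Also $|Z_j|\leq4|W_j|$. So lemma \ref{lem_step} applies, and $|Z_{j+1}|\leq|Z_j|+2$. By \eqref{eq_dist}, using again $\im\gamma>0$,
\[r_j\leq\frac Cj\ \text{ if }j\leq\frac q2,\qquad r_j\leq\frac C{\dist(j,q\Z)+\log q}\ \text{ if }j>\frac q2.\]
Thus $\sum r_j=O(\log t)$ and $\sum r_j^2=O(1/T+1/\log q)$, where the sums are over $T\leq j<t$. Summing \eqref{eq_W} gives the estimate for $W_t$. Summing \eqref{eq_tau} gives
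\[\tau_t=\tau_T+(t-T)+\Sigma_t+O\Bigl(T^{-1/b}+\frac1{\log q}\Bigr).\]
This completes the induction. Since $\Sigma_t$ does not depend on $p$, and $T$ can be taken arbitrarily large, the last formula also proves \eqref{eq_phase}.
\end{proof}

\subsection{The control of the new basin}

\subsubsection{Averaging}

In the next lemma and its corollary, we only use \eqref{eq_AB} and the fact that $\lambda$ and $\mu$ have coprime orders $q$ and $b$. Set
\[\alpha:=\frac1m\sum_{j=0}^{m-1}A_j,\quad\beta:=\frac1m\sum_{j=0}^{m-1}B_j,\quad\tilde\zeta:=\zeta e^{\alpha/q},\quad\tilde\omega:=\omega e^{\beta/b},\]
\[X:=\tilde\zeta^q,\qquad Y:=\tilde\omega^b,\qquad\rho:=\max(|X|,|Y|).\]
Let $c_1$ be the coefficient of $\zeta^q$ in $A_m$, and let $c_2$ be the coefficient of $\omega^b$ in $B_m$. Both have modulus at most $M$.

\begin{lemma}\label{lem_average}
There is $\rho_0>0$ such that, where $\rho\leq\rho_0$,
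\[\tilde\zeta\circ F^m=\tilde\zeta\exp\frac{c_1X+O(\rho^2)}q\quad\text{and}\quad\tilde\omega\circ F^m=\tilde\omega\exp\frac{c_2Y+O(\rho^2)}b.\]
The number $\rho_0$ and the implied constants depend only on $M$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Set $\rho_1:=e^{-2M}$. If $\max(|\tilde\zeta|^q,|\tilde\omega|^b)<\rho_1$, the map
\[(\sigma,\sigma')\mapsto(\alpha,\beta)\bigl(\tilde\zeta e^{-\sigma/q},\tilde\omega e^{-\sigma'/b}\bigr)\]
sends $D(0,2M)^2$ into $\overline D(0,M)^2$. So it has a unique fixed point, which depends holomorphically on $(\tilde\zeta,\tilde\omega)$. Hence $(\tilde\zeta,\tilde\omega)$ maps $\{\rho<\rho_1\}$ isomorphically onto a bidisk. From $A_j\circ F=A_{j+1}-A_1$ we get $\alpha\circ F=\alpha-A_1+A_m/m$, and similarly for $\beta$. In the new coordinates, $F$ therefore becomes
\begin{equation}\label{eq_tilde}
(\tilde\zeta,\tilde\omega)\mapsto\bigl(\lambda\tilde\zeta e^{A_m/(qm)},\,\mu\tilde\omega e^{B_m/(bm)}\bigr).
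\end{equation}

\textbf{Step 2.} Give $\zeta$ the weight $1/q$ and $\omega$ the weight $1/b$. Let $d>0$ be the lowest weight of a monomial in $A_m$ or $B_m$. (If both functions vanish, there is nothing to prove.) We have
\[A_m\circ F-A_m=A_1\circ F^m-A_1.\]
Since $A_1$ has no constant term, the right side only has terms of weight greater than $d$. So the part of weight $d$ of $A_m$ is invariant under the linear part $\Lambda$ of $F$. The same holds for $B_m$. The invariant monomials are the monomials in $\zeta^q$ and $\omega^b$. Hence $d\geq1$. In view of the vanishing on the axes, the parts of weight $1$ of $A_m$ and $B_m$ are $c_1\zeta^q$ and $c_2\omega^b$. These facts remain true in the coordinates $(\tilde\zeta,\tilde\omega)$, which we use from now on.

\textbf{Step 3.} The Schwarz lemma on the disks $u\mapsto(u^b\tilde\zeta,u^q\tilde\omega)$ gives $|A_m|,|B_m|\leq M\rho/\rho_1$. By Cauchy's estimate, for $\rho$ small and $|\sigma|,|\sigma'|\leq1$,
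\[A_m\bigl(\tilde\zeta e^{\sigma/q},\tilde\omega e^{\sigma'/b}\bigr)=A_m(\tilde\zeta,\tilde\omega)+O\bigl(\rho(|\sigma|+|\sigma'|)\bigr).\]
By \eqref{eq_tilde}, for $j\leq m$, the map $F^j$ differs from $\Lambda^j$ by factors $e^{\sigma/q}$ and $e^{\sigma'/b}$ with $\sigma,\sigma'=O(\rho)$. Hence
\[q\log\frac{\tilde\zeta\circ F^m}{\tilde\zeta}=\frac1m\sum_{j<m}A_m\circ F^j=\frac1m\sum_{j<m}A_m\circ\Lambda^j+O(\rho^2).\]
The last average is a holomorphic function of $(X,Y)$ on $\{\rho<\rho_1\}$, bounded by $M$. By step 2, it equals $c_1X+O(\rho^2)$. The second coordinate is treated in the same way.
\end{proof}

\begin{corollary}\label{cor_trap}
Given $M$, $c>0$ and $\eta\in(0,1)$, there is $\rho_*>0$ with the following property. Suppose $|c_1|,|c_2|\geq c$. Consider a point of $\D^2$ with $0<|X|,|Y|\leq\rho_*$ such that the numbers
\[\xi:=-\frac1{c_1X}\quad\text{and}\quad\xi':=-\frac1{c_2Y}\]
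have arguments in $[-\pi+\eta,\pi-\eta]$. Then its orbit under $F^m$ stays in $\D^2$, and for all $k\geq0$,
\[\Bigl|\frac{\xi_{km}}{\xi+k}-1\Bigr|\leq\frac12\quad\text{and}\quad\Bigl|\frac{\xi'_{km}}{\xi'+k}-1\Bigr|\leq\frac12.\]
\end{corollary}

\begin{proof}
We have $|\xi+k|\geq\sin(\eta/2)(|\xi|+k)$, and the same for $\xi'$. Suppose the estimates hold up to $k$. Then $\rho_{jm}\leq C/(\rho_*^{-1}+j)$ for $j\leq k$, where $C$ depends only on $M$, $c$ and $\eta$. For $\rho_*$ small, lemma \ref{lem_average} applies and gives
\[\xi_{(j+1)m}=\xi_{jm}+1+O\bigl(\rho_{jm}^2|\xi_{jm}|\bigr).\]
Summing, we get $\xi_{(k+1)m}=\xi+k+1+O\bigl(\rho_*(|\xi|+k)\bigr)$. For $\rho_*$ small, this is the estimate at $k+1$. The same argument applies to $\xi'$.
\end{proof}

\subsubsection{The coefficients $c_1$ and $c_2$}

On the axis $x=0$, equation \eqref{eq_W} gives $B_m\sim-m/W=-\omega^b/4$ as $\omega\to0$. So
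\[c_2=-1/4.\]
The coefficient $c_1$ is determined by the restriction $P_\lambda$ of $F$ to the axis $y=0$. It does not depend on $s$. To bound it from below, we use the horn map of $P:=P_{\lambda_0}$.

For $h$ large, the set $\{\im\tau_\infty>h\}$ in the $x$-plane has $a$ components, and $\tau_\infty$ maps each of them isomorphically onto a half-plane. Fix one of them, and call it $H$. It lies in the intersection of an attracting and a repelling petal. Since $e:=\tau_\infty\circ P-\tau_\infty-1=O(Z^{-2})$, the series
\[\phi_+:=\tau_\infty+\sum_{t\geq0}e\circ P^t\quad\text{and}\quad\phi_-:=\tau_\infty-\sum_{t<0}e\circ P^t\]
converge on $H$, where $P^{-1}$ is the inverse branch fixing $0$. They are attracting and repelling Fatou coordinates, conjugating $P^a$ to the translation by $a$. Both differ from $\tau_\infty$ by $O(1/\im\tau_\infty)$. So on an upper half-plane, the horn map $\mathcal E:=\phi_+\circ\phi_-^{-1}$ has an expansion
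\[\mathcal E(u)=u+\sum_{l\geq1}e_l\exp(2i\pi lu/a).\]

We use the following consequence of the covering properties of horn maps (see \cite{sh} and \cite{be}).

\begin{theorem*}[Epstein, Shishikura]
If the polynomial $P$ has a single critical point, then $e_1\neq0$.
\end{theorem*}

Let us recall the reason. The map $\phi_-^{-1}$ extends to an entire function, and $\phi_+$ extends to the basin of its petal under $P^a$. This basin contains one critical value of $P^a$. The extended horn map is then a ramified covering of $\C/a\Z$ with a single critical value. It is not the identity near the upper end, since otherwise the entire function would be bounded. In the coordinate $\exp(2i\pi u/a)$, it has a parabolic point at $0$. By Fatou's argument, each petal of that point attracts the critical value. So there is only one petal, which means that $e_1\neq0$.

\begin{lemma}\label{lem_c1}
We have $\liminf_{q\to+\infty}|c_1|>0$.
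\end{lemma}

\begin{proof}
Suppose $c_1\to0$ along a sequence of primes $q$. Fix a large $h$ and the point $x\in H$ with $\tau_\infty(x)=ih$. Let $(x_t)$ be its orbit under $P_\lambda$. By lemma \ref{lem_bidisk}, $\tau_t=ih+t+O(1)$ for $t\leq m$. Moreover, for $k\leq b$, we have $\zeta(x_{kq})=\zeta(x)\exp(2i\pi\sigma/(aq))$ with $|\sigma|\leq M_0$. As a function of $\sigma$, the point with this coordinate is an inverse branch of $\tau-\tau(x)$. It converges to the inverse branch of $\tau_\infty-ih$ with values in $H$. So, after extraction, $x_{kq}\to x^{(k)}\in H$ and $\tau_{kq}-kq\to\tau_\infty(x^{(k)})$.

Sum \eqref{eq_tau}, with $1/W=0$, over $kq\leq t<(k+1)q$. By \eqref{eq_Xi}, the terms $i\eps\kappa/\Xi_t$ have sum $o(1)$. By \eqref{eq_dist}, the remainders are bounded by $C/(1+\dist(t,q\Z))^2$. Dominated convergence gives
\[\tau_\infty(x^{(k+1)})-\tau_\infty(x^{(k)})=\sum_{t\geq0}e\bigl(P^tx^{(k)}\bigr)+\sum_{t<0}e\bigl(P^tx^{(k+1)}\bigr).\]
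This says that $\phi_-(x^{(k+1)})=\phi_+(x^{(k)})$. Hence $\phi_-(x^{(b)})=\mathcal E^b(\phi_-(x))$. As $\phi_-$ is a Lipschitz function of $\tau_\infty$ at large heights, we obtain, with $C$ independent of $h$,
\[|e_1|e^{-2\pi h/a}\leq C\bigl|\tau_\infty(x^{(b)})-\tau_\infty(x)\bigr|=\frac{Ca}{2\pi}\lim|A_m(x)|.\]

On the other hand, lemma \ref{lem_average} gives $A_m+\alpha\circ F^m-\alpha=c_1X+O(X^2)$ on the axis. There, $\alpha$ is a bounded holomorphic function of $q\log\zeta$ in the left half-plane, and $F^m$ adds $A_m$ to this variable. So for $h$ large, Cauchy's estimate gives $|\alpha\circ F^m-\alpha|\leq|A_m|/2$ at $x$. Since $|X(x)|\leq Ce^{-2\pi h/a}$ and $c_1\to0$, we get $\lim|A_m(x)|\leq Ce^{-4\pi h/a}$. Letting $h\to+\infty$, we find $e_1=0$. This is a contradiction.
\end{proof}

\subsection{The proof}

We now prove proposition \ref{prop_key}.

\medskip\noindent\textbf{Step 1. The sign of the drift.}
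By lemma \ref{lem_basin}, a small change of $s_0$ preserves the hypotheses. It moves the orbits of points of $E$ by a small amount, uniformly in time. By lemma \ref{lem_gamma}, we may therefore assume that $\im\gamma(s_0)\neq0$. Complex conjugation of the variables and the parameters replaces $\gamma$ by $\bar\gamma$. So we may assume that $\im\gamma(s_0)>0$.

\medskip\noindent\textbf{Step 2. The choice of constants.}
Choose closed balls $L_0,\dots,L_N\subset\B_{\theta_0}$ such that $L_0\subset O$ and $E\subset L:=\bigcup L_i$. Set
\[\psi(p,s):=\frac{2\pi}a\re\Phi(p,s).\]
The function $\psi(\cdot,s_0)$ is pluriharmonic and not constant on any ball, so its level sets have volume zero. Let $p_*$ be the center of $L_0$. We can find points $p_+$ and $p_-$ in the interior of $L_0$, and then $\eta>0$, such that
\begin{itemize}
\item $2\eta<\pm\bigl(\psi(p_\pm,s_0)-\psi(p_*,s_0)\bigr)<1$;
\item for every arc of length $4\eta$ in $\R/2\pi\Z$, the points $p\in L$ for which $\psi(p,s_0)$ lies in this arc form a set of volume less than $\delta/(N+1)$.
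\end{itemize}
Let $D$ be a closed disk centered at $s_0$. We take it so small that the hypotheses of lemma \ref{lem_climb} hold and $|\psi(p,s)-\psi(p,s_0)|<\eta/4$ on $L\times D$. We also require that its radius is less than $\delta/2$ and that
\[|F^t_{(\lambda_0,\mu,s)}-F^t_{\theta_0}|<\delta/2\quad\text{on $E$, for all $t\geq0$ and $s\in D$.}\]
Let $M$ be given by lemma \ref{lem_bidisk}. By lemma \ref{lem_c1}, there is $c\in(0,1/4]$ with $|c_1|\geq c$ for $q$ large. Let $\rho_*$ be given by corollary \ref{cor_trap}, and fix an integer $J\geq\max(20,5/\rho_*)$. From now on, only $q$ varies.

\medskip\noindent\textbf{Step 3. The position at time $Jm$.}
Let $(p,s)\in L\times D$. By \eqref{eq_climb}, at time $Jm$ the height tends to $+\infty$ with $q$, and $\omega^b\to4/J$. So $F^{Jm}(p)\in\D^2$, and $X_{Jm}$ is nonzero and tends to $0$. At that point,
\[B_j=\log\frac{W_{Jm}}{W_{Jm+j}}=-\log\Bigl(1+\frac j{Jm}\Bigr)+o(1).\]
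Hence $0<|Y_{Jm}|\leq5/J\leq\rho_*$, and $\arg(-c_2Y_{Jm})\to0$.

On each set $L_i\times D$, there is a continuous branch of $\arg(c_1X_{Jm})$ of the form
\[\vartheta(p,s)=\frac{2\pi}a\re\tau_{Jm}(p,s)+\im\alpha\bigl(F^{Jm}(p)\bigr)+\text{constant}.\]
The function $\alpha$ is bounded and holomorphic in the variables $q\log\zeta$ and $b\log\omega$, on a product of left half-planes. Compare two points $p,p'\in L_i$ at time $Jm$, for the same $s$. Their first variables differ by $O(1)$ and have real parts tending to $-\infty$. Their second variables differ by $o(1)$ and have real parts less than $-1$. By Cauchy's estimates, the two values of $\alpha$ differ by $o(1)$. So \eqref{eq_phase} gives, for $q$ large,
\begin{equation}\label{eq_theta}
\bigl|\vartheta(p,s)-\vartheta(p',s)-\psi(p,s_0)+\psi(p',s_0)\bigr|<\eta\qquad(p,p'\in L_i,\ s\in D).
\end{equation}

\medskip\noindent\textbf{Step 4. The choice of $s$ and $E'$.}
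By \eqref{eq_climb},
\[\vartheta(p_*,s)-\vartheta(p_*,s_0)=\frac{2\pi}a\re\bigl(\gamma(s)-\gamma(s_0)\bigr)\log q+O(1).\]
By lemma \ref{lem_gamma}, $\re\gamma$ is not constant on $D$. So for $q$ large, there is $s\in D$ with $\vartheta(p_*,s)\in2\pi\Z$. We fix such an $s$, and we normalize the branch on $L_0$ by $\vartheta(p_*,s)=0$. The parameter $\theta:=(\lambda,\mu,s)$ is admissible and satisfies (1). Set
\[E':=\bigl\{p\in E~;~\dist(\vartheta(p,s),2\pi\Z)\geq\eta\bigr\}.\]
This set is compact. By \eqref{eq_theta}, on $(E\setminus E')\cap L_i$ the function $\psi(\cdot,s_0)$ takes its values in an arc of length $4\eta$. This proves (2).

\medskip\noindent\textbf{Step 5. The orbits of points of $E'$.}
For $p\in E'$, corollary \ref{cor_trap} applies to $F^{Jm}(p)$. It shows that $|X_t|$ and $|Y_t|$ are comparable to $1/t$ as $t\to+\infty$. So $p\in\B_\theta$.

Together with \eqref{eq_AB}, it also shows that $|\zeta_t|^q\leq C|X_{Jm}|$ and $|W_t|\geq2m$ for all $t\geq Jm$, with $C$ independent of $q$. Thus, after time $Jm$, the height never drops below $\im\gamma\,\log q-O(1)$. Using \eqref{eq_climb} and lemma \ref{lem_zone}, we get
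\[r_t\leq\frac C{\log\min(t,q)}\quad\text{for all }t\geq T,\]
with $C$ and $T$ independent of $q$. So there is a time $T'$, independent of $q$, after which the orbits of $p$ under $F_\theta$ and under $F_{(\lambda_0,\mu,s)}$ both stay within $\delta/4$ of the origin. Up to time $T'$, these orbits are $\delta/2$-close if $q$ is large. This proves (3).

\medskip\noindent\textbf{Step 6. An escaping point.}
By \eqref{eq_theta}, we have $\eta<\pm\vartheta(p_\pm,s)<\pi$. So corollary \ref{cor_trap} applies to $F^{Jm}(p_\pm)$, and $p_\pm\in\B_\theta$. Follow the branch $\vartheta=q\arg\tilde\zeta+\text{constant}$ along their orbits under $F^m$. Its increments are small by lemma \ref{lem_average}. So after $k$ steps it equals
\[\pm\pi-\arg(\xi+k)-\arg\frac{\xi_{km}}{\xi+k},\]
with principal arguments and the notation of the corollary. The second term tends to $0$, and the third has modulus at most $\pi/6$.

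Hence, at all large times which are multiples of $m$, the ratio $\tilde\zeta_t(p_+)/\tilde\zeta_t(p_-)$ has argument in $[\pi/q,3\pi/q]$. Since $z/\tilde\zeta$ has a nonzero limit at the origin, $z_t(p_+)/z_t(p_-)$ does not tend to $1$. By lemma \ref{lem_escape}, applied to the admissible parameter $\theta$, the ball $L_0\subset O$ is not contained in $K_\theta$. This proves (4), and completes the proof of proposition \ref{prop_key}.\qed

\appendix

\section{The drift coefficient}\label{app}

We prove lemma \ref{lem_gamma} by showing that $\partial f_2/\partial s\neq0$ at $s=0$. This is the only place where we need the orders to be prime. Throughout, $\lambda=\lambda_0$ and $P=P_\lambda$. We write $[x^n]\varphi$ for the coefficient of $x^n$ in $\varphi$.

For $s=0$, the coordinates of section \ref{sec_normal} are given by $z=H_1(x)$ and $w=H_2(y)$. In these coordinates the map is
\[F^0(x,y)=\bigl(\lambda xe^{f^0(x)},\mu ye^{g^0(y)}\bigr),\qquad f^0=f_0x^a+O(x^{a+1}),\quad g^0=O(y^b).\]
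Write $\hat x:=\lambda xe^{f^0(x)}$, so that $P(H_1(x))=H_1(\hat x)$. For $k=2,3$, set
\[G_k:=[x^{a+1}]\,\frac{H_1(x)^k}{H_1'(\lambda x)}.\]

\medskip\noindent\textbf{Claim 1.} At $s=0$, we have $\partial f_2/\partial s=\lambda^{-1}G_2\cdot[y^b]H_2$.

\begin{proof}
To first order in $s$, the normalizing coordinates are $(xe^{s\chi},ye^{s\chi'})$, with $\chi$ divisible by $x$. So at $s=0$,
\[\frac{\partial f}{\partial s}=\frac{H_1(x)^2H_2(y)}{\hat x\,H_1'(\hat x)}+\chi\circ F^0-\chi-\chi\cdot x\frac{df^0}{dx}.\]
Modulo the ideal $(x^{a+1},y^{b+1})$, the last three terms reduce to $\chi(\lambda x,\mu y)-\chi(x,y)$. This has no term in $x^ay^b$. The first term gives the claim.
\end{proof}

\noindent\textbf{Claim 2.} We have $G_2+\frac23G_3=af_0$ and $f_0=[x^{a+1}]\bigl(H_1^2+\frac13H_1^3\bigr)$.

\begin{proof}
The second identity is obtained by comparing the coefficients of $x^{a+1}$ in $P(H_1(x))=H_1(\hat x)$. Differentiating this equation, we get, with $\varphi:=H_1/H_1'=x+\cdots$,
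\[\frac{H_1\cdot P'(H_1)-P(H_1)}{H_1'(\hat x)}=\varphi(x)\frac{d\hat x}{dx}-\varphi(\hat x).\]
Since $zP'(z)-P(z)=\lambda(z^2+\frac23z^3)$, the coefficient of $x^{a+1}$ on the left is $\lambda(G_2+\frac23G_3)$. On the right, it is $\lambda af_0$.
\end{proof}

Set $\varpi:=\lambda-1$. As $a$ is prime, $\varpi$ generates a prime ideal of $\Z[\lambda]$. The corresponding valuation $\nu$ of $\mathbb Q(\lambda)$ satisfies $\nu(\varpi)=1$ and $\nu(a)=a-1$. Write $H_1(x)=\varpi\,k(x/\varpi)$ with $k(u)=\sum k_nu^n$ and $k_1=1$. For $2\leq n\leq a$, the equation $P(H_1(x))=H_1(\hat x)$ gives
\[\frac{\lambda^{n-1}-1}{\varpi}\,k_n=[u^n]\Bigl(k^2+\frac\varpi3k^3\Bigr).\]
The factor on the left is congruent to $n-1$ modulo $\varpi$, so it is a unit. By induction, $\nu(k_n)\geq0$ and $k_n\equiv1$ modulo $\varpi$ for $n\leq a$. In particular, $[x^a]H_1\neq0$. The same argument, applied to $\mu$, gives
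\[[y^b]H_2\neq0.\]

Modulo $\varpi$, the series $k$ agrees with $u/(1-u)$ up to degree $a$. So $k(u)^3/k'(\lambda u)$ agrees with $u^3/(1-u)$ up to degree $a+1$, and $\nu(G_3)=2-a<0$. By claim 2, $\nu(f_0)\geq1-a$, so $\nu(af_0)\geq0$. As $a\geq5$, the number $2/3$ is a unit. Therefore
\[G_2=af_0-\tfrac23G_3\neq0.\]
By claim 1, this proves lemma \ref{lem_gamma}.\qed

\begin{thebibliography}{ABDPR}

\bibitem[ABDPR]{abdpr} M.~Astorg, X.~Buff, R.~Dujardin, H.~Peters and J.~Raissy, \emph{A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. 184 (2016).

\bibitem[BRZ]{brz} F.~Bracci, J.~Raissy and D.~Zaitsev, \emph{Dynamics of multi-resonant biholomorphisms}, Int. Math. Res. Not. (2013).

\bibitem[BZ]{bz} F.~Bracci and D.~Zaitsev, \emph{Dynamics of one-resonant biholomorphisms}, J. Eur. Math. Soc. 15 (2013).

\bibitem[Br]{br} A.~D.~Brjuno, \emph{Analytical form of differential equations}, Trans. Moscow Math. Soc. 25 (1971) and 26 (1972).

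\bibitem[BC]{bc} X.~Buff and A.~Ch\'eritat, \emph{Quadratic Julia sets with positive area}, Ann. of Math. 176 (2012).

\bibitem[BE]{be} X.~Buff and A.~L.~Epstein, \emph{A parabolic Pommerenke--Levin--Yoccoz inequality}, Fund. Math. 172 (2002).

\bibitem[FMS]{fms} B.~Fayad, J.-P.~Marco and D.~Sauzin, \emph{Attracted by an elliptic fixed point}, Ast\'erisque 416 (2020).

\bibitem[Ha]{ha} M.~Hakim, \emph{Analytic transformations of $(\C^p,0)$ tangent to the identity}, Duke Math. J. 92 (1998).

\bibitem[La]{la} P.~Lavaurs, \emph{Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}, thesis, Universit\'e Paris-Sud (1989).

\bibitem[LRT]{lrt} M.~Lyubich, R.~Radu and R.~Tanase, \emph{Hedgehogs in higher dimensions and their applications}, Ast\'erisque 416 (2020).

\bibitem[Mi]{mi} J.~Milnor, \emph{On the concept of attractor}, Comm. Math. Phys. 99 (1985).

\bibitem[PM]{pm} R.~P\'erez-Marco, \emph{Sur une question de Dulac et Fatou}, C. R. Acad. Sci. Paris 321 (1995).

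\bibitem[Sh]{sh} M.~Shishikura, \emph{Bifurcation of parabolic fixed points}, in The Mandelbrot set, theme and variations, London Math. Soc. Lecture Note Ser. 274 (2000).

\bibitem[Y]{y} J.-C.~Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).

\end{thebibliography}

\end{document}
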